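# Critical percolation among Brownian loop-soup clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keep the loops of diameter at least $\varepsilon$ in a Brownian loop-soup of intensity $c$, colour each of their clusters by a fair coin, and fill the rest of the domain with critical percolation on a fine lattice. We prove that when $c$ is below an absolute constant, the crossing probabilities converge as the mesh and then $\varepsilon$ tend to zero. The limit is conformally invariant. It is given by $\mathrm{SLE}_{\kappa'}(\kappa'/2-3;\kappa'/2-3)$, where $\kappa'\in(4,6)$ has central charge $c$. For an interval of parameters, and at the level of crossing probabilities, this identifies the CLE percolation of Miller, Sheffield and Werner as the limit of Bernoulli percolation in the carpet, in agreement with a conjecture of Sheffield.

**Résumé.** On colorie à pile ou face les amas formés par les grands lacets d'une soupe de lacets browniens, et l'on complète par une percolation critique. Pour une intensité assez petite, les probabilités de croisement convergent vers celles de la percolation dans le tapis du CLE.

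## 1 Introduction

### 1.1 General goal

A Brownian loop-soup of intensity $c\le1$ defines a conformal loop ensemble $\mathrm{CLE}_\kappa$, with $\kappa\in(8/3,4]$, through the boundaries of its clusters [SW]. Qian and Werner [QW] and Qian [Q] have described the loop-soup given all or part of these boundaries. One motivation in [Q] is to learn about CLE from the subcritical loop-soups. The dual parameter $\kappa'=16/\kappa$ has the same central charge $c$, but for $c<1$ its curves are not simple and are not cluster boundaries. Our aim is to show that this side of the duality also arises from the loop-soup, once ordinary percolation is added.

Sheffield [Sh, Section 8] proposed to treat each hole of a $\mathrm{CLE}_\kappa$ as a single face of a fine hexagonal lattice, and to colour all faces by fair coins. He conjectured that the limiting interfaces are the trunks of the symmetric $\mathrm{SLE}_\kappa(\kappa-6)$ exploration. Miller, Sheffield and Werner [MSW] constructed these curves and characterized them as the only conformally invariant Markovian candidates. They did not address the convergence of an actual percolation model.

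The difficulty is that a finite approximation requires a cutoff, which breaks conformal invariance. One expects the number of pivotal holes at the cutoff scale to grow like a power, so changing the cutoff is not obviously a small perturbation. Moreover, Smirnov's observable satisfies no known boundary condition on the holes.

We prove the following for small $c$, with the cutoff placed on the Brownian loops.

- Open and closed pivotal holes cancel so precisely that all the loops at a small scale together have a polynomially small effect.
- The crossing probabilities therefore converge, and their limit is conformally invariant.
- The limit is the one predicted by CLE percolation.

### 1.2 Background

**Loop-soups and pinned loops.** Let $\mu$ be the Brownian loop measure [LW], normalized so that the intensity $c\mu$ gives $\mathrm{CLE}_\kappa$ with $c=(3\kappa-8)(6-\kappa)/(2\kappa)$. In the half-plane $\mathbb H$, let $p(r)$ be the probability that the CLE loop around $i$ meets $B(0,r)$. We use the following results of [SW], which are also reviewed in [Q].

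- The function $p$ varies regularly at $0$ with index $\alpha=8/\kappa-1$. A loop of diameter at least $t$ meets $B(0,r)$ with probability at most $Cp(r/t)$.
- Divided by $p(r)$, the intensity of these loops converges as $r\to0$ to the corresponding part of a measure $\nu$ on loops pinned at $0$.
- The loops met by a path grown from the boundary form, after uniformization, a Poisson point process of intensity $\nu$.

**CLE percolation.** Let $c<1$, so that $1<\alpha<2$. For a hull $K$, let $g_K$ map $\mathbb H\setminus K$ onto $\mathbb H$ with $g_K(z)=z+o(1)$ at infinity. If $\gamma$ is a pinned loop, $g_\gamma$ sends $0$ to two points $x_\pm(\gamma)$. The symmetric $\mathrm{SLE}_\kappa(\kappa-6)$ attaches the loops of a Poisson process of intensity $\nu$ one after the other, and continues from $x_-$ or $x_+$ according to fair coins [Sh, SW, WW]. Seen from the growth point, a vector $y$ of boundary points is thus a Markov process with generator
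$$\mathcal AF(y)=\mathrm{p.v.}\int\Big(\tfrac12F(g_\gamma(y)-x_-)+\tfrac12F(g_\gamma(y)-x_+)-F(y)\Big)\,\nu(d\gamma).\tag{1.1}$$
By [MSW], this exploration is a continuous curve. Its trunk, obtained by erasing the loops, is the target-invariant process $\mathrm{SLE}_{\kappa'}(\kappa'/2-3;\kappa'/2-3)$.

**Critical percolation.** For independent fair colours on the hexagons, Cardy's formula holds along all sequences of domains that converge in the Carathéodory sense [Sm, KhS]. Interfaces converge to $\mathrm{SLE}_6$, and the full scaling limit is conformally invariant [CN]. We also use the RSW estimates, including their form in terms of extremal length [KS]. The exponents for three alternating arms in a half-plane and for five polychromatic arms in the plane both equal $2$, with bounds up to constants [N].

**Related convergence results.** At $c=1$, colouring the clusters of a cable-graph loop-soup gives the sign of a discrete Gaussian free field [L], whose level lines were treated by Schramm and Sheffield [SS]. Recent preprints establish the convergence of random-cluster interfaces for $1\le q\le4$ [O1] and Cardy's formula for Voronoi percolation [O2]. Through the Edwards–Sokal coupling, the former concern percolation on special lattice carpets that are built from the random-cluster model itself. We use none of these results.

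### 1.3 Main result

A *lattice domain* is a simply connected finite union of hexagons of mesh $\delta$. In such a domain, sample a loop-soup of intensity $c$ and keep the loops of diameter at least $\varepsilon$. Glue two hexagons if one of these loops visits both. We call the resulting classes *cells*, so an unvisited hexagon is a cell by itself. Colour the cells $+$ or $-$ by independent fair coins.

A *rectangle* $Q=(D;x_1,x_2,x_3,x_4)$ is a simply connected domain with four prime ends in cyclic order. For a lattice rectangle, let $\mathbf P_{\delta,\varepsilon}(Q)$ be the probability that a $+$ path joins the arcs $(x_4x_1)$ and $(x_2x_3)$.

**Theorem 1.1.** *There exists $c_0>0$ such that the following holds for $0<c\le c_0$ and $\kappa'=16/\kappa(c)$. Let $Q_\delta$ be uniformly bounded lattice rectangles that converge to $Q$ in the Carathéodory sense. Then*
$$U(Q)=\lim_{\varepsilon\to0}\lim_{\delta\to0}\mathbf P_{\delta,\varepsilon}(Q_\delta)$$
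*exists and is conformally invariant. It equals the probability that an $\mathrm{SLE}_{\kappa'}(\kappa'/2-3;\kappa'/2-3)$ in $D$ from $x_1$ to $x_3$, with force points on both sides of $x_1$, hits $(x_2x_3)$ before $(x_3x_4)$.*

The boundary exponent of this process is $1/2-\kappa/16$ [MW], while Cardy's exponent is $1/3$.

The theorem falls short of Sheffield's full conjecture. The constant $c_0$ is not explicit, we treat crossing probabilities averaged over the loop-soup rather than curves, and our discretization of the holes differs from his.

Here is the idea of the proof. By Russo's formula, it suffices to show that adding a loop of size $\ell$ changes a crossing probability by $O(\ell^{2+\sigma})$ on average, for some $\sigma>0$. In ordinary percolation, the four-arm bound gives only $\ell^{5/4}$. The symmetry between the colours improves the exponent to $2$, and a rotation of order three improves it further (Section 3). We show that this gain survives in loop-soup models whose crossing probabilities are close to Cardy's (Sections 4 and 5). The gain in turn keeps the model close to Cardy's formula, which closes the argument (Section 6).

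The reduction of universality to a difference of pivotal probabilities is due to Beffara [B]. The view of conformal invariance as independence of a local density goes back to Benjamini and Schramm [BS]. We also borrow the "faces" of Garban, Pete and Schramm [GPS], and Cardy's relation between radial SLE and Dyson's Brownian motion [C].

## 2 Notations

By scaling, we assume that all lattice domains lie in the unit disc $\mathbb U$. The constants $C$ may change from line to line.

**Intensities.** An *intensity* is a measurable function $\lambda$ from loops to $[0,c]$ that vanishes on loops of diameter less than $\varepsilon$. We write $\mathbf P_\lambda$ for the model built from a Poisson process of intensity $\lambda\mu$. Thus $\mathbf P_0$ is ordinary percolation.

**States and patterns.** A *state* $S$ is a lattice domain $D$ with a colouring of its boundary. The colour changes are its *marks*. The interfaces pair the marks, and this pairing is the *pattern*. Since the colours are symmetric, the law of the pattern depends only on $D$ and the marks. A rectangle is a state with four marks, and it is crossed when $x_1$ is paired with $x_2$.

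**The Markov property.** Reveal the cell $K$ of a hexagon adjacent to the boundary, with its loops and its colour. The loops that avoid $K$ still form a Poisson process, so the components of $D\setminus K$ are independent states. We always reveal cells in this manner. To *explore* from a mark is to reveal the cells met by its interface. This does not increase the number of marks in any component. When a base point $z$ is given, the new state is the component of $z$, and the other components are revealed entirely.

**Charts.** A *chart* is a conformal map $f:\mathbb U\to D$. The chart at $z$ has $f(0)=z$ and $f'(0)=r(S)>0$. We use charts to view subsets of $D$ as subsets of $\mathbb U$.

**Small quantities.** We say that $(H_\eta)$ holds in a domain $\Omega$ if $c,\varepsilon\le\eta$ and
$$|\mathbf P_\lambda(Q)-\mathbf P_0(Q)|\le\eta\quad\text{for every lattice rectangle }Q\subset\Omega .$$
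The mesh $\delta$ is always small in terms of $\varepsilon$ and $\eta$. We write $\varpi$ for a quantity that tends to $0$ with $\delta$ when $\varepsilon$ is fixed. In Sections 4 and 5, $o(1)$ denotes a quantity that tends to $0$ with $\eta$. Both are uniform over the states and intensities under consideration.

**Arms.** For $x\in\partial\mathbb U$, consider the half-annulus $\{s<|w-x|<s'\}$ in a chart. Let $A_k(s,s')$ be the event that it is crossed by $k$ paths of alternating colours, for some recolouring of the hexagons whose cells meet $B(x,s)$ or leave $B(x,s')$.

The half-annulus is *resolved* if the points $f((1-t)x)$, $s\le t\le s'$, are at distance at least $\delta^{2/3}$ from $\partial D$. By Koebe's theorem, this is automatic when $|f'(0)|$ and $s$ are bounded below in terms of $\varepsilon$. Lemma 4.3 will show that for resolved half-annuli, under $(H_\eta)$ with $\eta$ small,
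$$\mathbf P_\lambda(A_1(s,s'))\le C(s/s')^{1/4},\qquad \mathbf P_\lambda(A_3(s,s'))\le C(s/s')^{7/4}.\tag{2.1}$$

**Bottlenecks.** If a half-annulus is not resolved, then up to bounded changes of $s$ and $s'$, a crosscut of diameter $C\delta^{2/3}$ separates its two ends. In that case we use the following fact.

(B) *Let $0<b<a<1$, and let $\beta$ be a crosscut of diameter at most $C\delta^a$. With probability $1-\varpi$, no loop comes within distance $\delta^b$ of $\beta$, and every monochromatic path that meets $\beta$ has diameter less than $\delta^b$.*

The first assertion follows from Beurling's estimate. The second then follows from RSW for ordinary percolation.

## 3 The case of an empty loop-soup

In this section $\lambda=0$. We use (2.1) and Lemma 4.2 in this case. Their proofs do not depend on the present section.

Let $\mathcal X_R$ be the set of rectangles with $0\in D\subset B(0,R)$ and conformal radius $r(Q)\ge1$ at $0$. Marks may coincide, so $\mathcal X_R$ is compact in the Carathéodory topology. A continuous function $\psi$ on $\mathcal X_R$ is an *odd martingale* if:

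- it vanishes when two marks coincide, and changes sign when the labels are shifted cyclically by one;
- it is a martingale along radial $\mathrm{SLE}_6$ from any mark, until two marks meet or the conformal radius reaches $1$.

Two rectangles with charts $f,\tilde f$ at $0$ are *$s$-close* if $\tilde f^{-1}\circ f$ is defined on $B(0,1-s)$ and moves points by at most $s$, and if corresponding marks are within distance $s$ in the charts. We fix $\sigma=10^{-3}$.

**Proposition 3.1.** *Let $\psi$ be an odd martingale with $|\psi|\le1$.*

*(i) For every $a<2$, $|\psi(Q)|\le C_a\,r(Q)^{-a}$.*

*(ii) Suppose also that $\psi$ is invariant under the rotation by $2\pi/3$, and that $|\psi(Q)-\psi(\tilde Q)|\le s^{1/40}$ for $s$-close rectangles. Then $|\psi(Q)|\le C\,r(Q)^{-2-2\sigma}$.*

*The constants do not depend on $R$.*

We need two lemmas. The first applies to any model that satisfies (2.1).

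**Lemma 3.2.** *Let $Q,\tilde Q$ be $s$-close lattice rectangles, with $\delta$ small, whose colourings agree on $f(B(0,1-4s))$. View their crossing indicators $F,\tilde F$ as functions of the colours in $B(0,r(Q)/8)$, the other colours being fixed. Outside an event of probability $Cs^{1/40}$, either $F=\tilde F$ or both functions are constant.*

*Proof.* Suppose first that two marks are within distance $s^{1/10}$. If $F$ or $\tilde F$ is not constant, an arm joins the short arc to the ball. This has probability at most $Cs^{1/40}$.

Otherwise, compare both rectangles with $Q^-=f(B(0,1-5s))$, with the marks projected radially. Suppose that $Q$ has a $+$ crossing while $Q^-$ has a transversal $-$ crossing; the other cases are symmetric. If the $-$ crossing ends within $s^{1/5}$ of a mark, then $A_1(Cs^{1/5},s^{1/10}/C)$ occurs at that mark.

If it does not, extend it to $\partial Q$ by two segments of length $Cs$ in the chart. The $+$ crossing meets one of these segments, so $A_3(Cs,s^{1/5}/C)$ occurs at one of $C/s$ boundary points. By (2.1), the total probability is at most $Cs^{1/40}+Cs^{2/5}$. None of these events involves the central ball. ∎

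Suppose that we grow radial $\mathrm{SLE}_6$ from $k$ marks in turn, by equal small amounts of capacity. As the steps shrink, the angles $\theta_1<\dots<\theta_k<\theta_1+2\pi$ converge to the diffusion with generator
$$\mathcal L=\frac1k\sum_j\Big(3\partial_j^2+\sum_{i\ne j}\cot\frac{\theta_j-\theta_i}2\,\partial_j\Big).$$
Time is the decrease of $\log r$. Let $T_t$ be the semigroup of this diffusion, killed when two angles meet.

**Lemma 3.3.** *We have $T_t1\le Ce^{-(k^2-1)t/12}$. If $k=4$ and $u(\theta_2,\theta_3,\theta_4,\theta_1+2\pi)=-u(\theta)$, then $\|T_tu\|_\infty\le Ce^{-2t}\|u\|_\infty$. If $u$ is also invariant under adding $2\pi/3$ to all angles, the rate $2$ improves to $9/4$.*

*Proof.* Let $h=\prod_{i<j}\sin((\theta_j-\theta_i)/2)^{1/3}$. Differentiation gives $\mathcal Lh=-\frac{k^2-1}{12}h$. Hence
$$T_tu=e^{-(k^2-1)t/12}\,h\,\hat T_t(u/h),$$
where $\hat T$ has generator $\frac3k(\Delta+\nabla\log h^4\cdot\nabla)$.

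Under $\hat T$, the mean angle $\bar\theta$ is a Brownian motion with generator $3k^{-2}\partial^2$, independent of the gaps. On a vector $v$ of sum zero, the derivative of the drift has quadratic form
$$-\frac1k\sum_{i<j}\frac{(v_i-v_j)^2}{\sin^2((\theta_j-\theta_i)/2)}\le-|v|^2 .$$
By the Bakry–Émery criterion, the gap process therefore has spectral gap at least $1$. The state space is bounded modulo $2\pi$, so Wang's Harnack inequality shows that $\hat T_1$ maps $L^2(h^4d\theta)$ boundedly to $L^\infty$; see [BGL] for both facts. Since $1/h\in L^2(h^4d\theta)$, the first claim follows.

Let $k=4$, and split $u/h$ into its average over the gaps and a remainder. The remainder decays in $L^2$ at rate $1$. The cyclic shift adds $\pi/2$ to $\bar\theta$, so the average contains only modes $e^{im\bar\theta}$ with $m\equiv2\pmod4$. These decay at rate $3m^2/16\ge3/4$. Under the additional symmetry, $3$ divides $m$, so $|m|\ge6$. Adding $5/4$ gives the two rates. ∎

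*Proof of Proposition 3.1.* We first show that if $Q,\tilde Q$ are $s$-close and both have conformal radius $L$, then
$$|\psi(Q)-\psi(\tilde Q)|\le C(L^{-2}+s^{1/40}).\tag{3.1}$$
Approximate them by lattice rectangles, and use the same percolation in both. Explore from the four marks until each interface ends or reaches $B(0,2)$. Up to an error that vanishes with the mesh, $\psi(Q)$ is the expected value of $\psi$ at the final state, counted as $0$ if fewer than four marks remain. This follows from Lemma 4.2, since (2.1) allows us to stop when two marks come close.

Let $G$ be the event that exactly four interfaces cross the annulus of radii $2$ and $L/8$, and that any two consecutive ones are adjacent to a common hexagon. On $G$ they enclose a rectangle $Q^*$ that depends only on the colours in the annulus. If $G$ holds and $B(0,2)$ is pivotal for $Q$, the final state is $Q^*$, and the colours determine its labels up to an even shift. If the ball is not pivotal, the final value is $0$. If it is pivotal and $G$ fails, there are five arms, which has probability at most $CL^{-2}$. By Lemma 3.2, the ball is pivotal for just one of the rectangles with probability at most $Cs^{1/40}$. This proves (3.1).

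Let $N(T)$ be the supremum of $|\psi(Q)|$ over all $R$, all odd martingales bounded by $1$, and all $Q$ with $r(Q)\ge T$. Take $Q$ with radius $T$, chart $f$ and angles $\theta$, and put $\varphi(z)=f(z/T)$. By conformal invariance of $\mathrm{SLE}_6$, the function $\chi=\psi\circ\varphi-\psi$ is an odd martingale on $\mathcal X_T$.

Since $\varphi(z)=z+O(|z|^2/T)$ on $B(0,T/2)$, Koebe's estimates show that a rectangle of radius $L$ is $C(L/T)^{1/6}$-close to its image under $\varphi$. So (3.1) bounds $\chi$ at radius $L$, and the martingale property extends this bound to larger radii. After scaling, we get
$$|\psi(Q)-\psi(T\mathbb U,\theta)|\le C\big(L^{-2}+(L/T)^{1/240}\big)N(T/L).\tag{3.2}$$

Let $e_n$ be the supremum of the left side for $T=e^n$, and let $u_n(\theta)=\psi(e^n\mathbb U,\theta)$. Growing the four marks in turn gives $|u_{n+1}-T_1u_n|\le e_n$. These differences have the same symmetries as $u_n$. By Lemma 3.3,
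$$\|u_n\|_\infty\le Ce^{-2n}+C\sum_{j<n}e^{-2(n-j)}e_j.\tag{3.3}$$

Suppose that $N(T)\le CT^{-a}$ for some $a<2$, which is true for $a=0$. Take $L=T^\beta$ with $\beta=10^{-3}$. Then (3.2) and (3.3) give the same bound with exponent $2\beta+(1-\beta)a$. Iteration proves (i).

For (ii), use the assumed modulus of continuity at $L=1$ in place of (3.1). This gives $e_n\le Ce^{-n/240}N(e^n)$. Moreover, (3.3) now holds with $9/4$ in place of $2$. As $2\sigma<1/240$, we conclude by (i). ∎

## 4 Models that are close to Cardy's formula

Throughout this section we assume $(H_\eta)$.

### 4.1 Large cells

Work in a chart. Let $X$ be either a half-disc $B(x,s)\cap\mathbb U$ with $s\le1/10$, in which case we put $t=1/2$, or the set $\mathbb U\setminus B(0,t)$ with a fixed $t\le1/2$, in which case we put $s=1$.

A cell $K$ is *deep* if it meets $B(0,t/100)$. Given $d_0<t/100$, let $d(K)=\max(d_0,\operatorname{dist}(0,K))$. Let $e(K)$ be the largest probability that a Brownian motion started in $B(0,d(K))$ reaches radius $t/100$ without touching $K$. We assume that the hexagons are small at all the scales involved.

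**Lemma 4.1.** *(i) For $J\ge2$, some cell that meets $B(x,s)$ leaves $B(x,Js)$ with probability at most $o(1)J^{-1.9}$.*

*(ii) A deep cell meets $X$ with probability at most $o(1)s^{1.9}$. Taking the maximum over such cells, with $\max\emptyset=0$,*
$$\mathbf E\big[\max d(K)^{-2.1}e(K)^{3/2}\big]\le o(1)s^{1.9}.$$

*Proof.* Suppose that a loop visits a hexagon. The loop has diameter at least $\varepsilon\gg\delta$, and $D$ has finitely many possible shapes near the hexagon. Koebe's theorem and Schwarz reflection therefore show that in the chart, the hexagon is at most $C$ times as large as the loop.

We can thus use the comparison with fractal percolation of [SW, Section 9], with loops enlarged by a bounded factor. For fixed $b>0$, the loops contained in a disc of radius $R$ form a cell of diameter $bR$ with probability $o(1)$, uniformly in $R$. In particular, all cells are small in the chart with probability $1-o(1)$.

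List the following nested curves as $S_0,S_1,\dots$. First come the *outer curves*, which are the arcs $\partial B(x,2^js)$ with $2^js\le1/4$, or the single circle $\partial B(0,t)$ in the second case. Then come the *inner circles* $\partial B(0,2^{-k}t/100)$, $k\ge0$. Let $w(i,j)$ be the product over the steps from $S_i$ to $S_j$ of a factor $2^{-9/4}$ between inner circles, and $2^{-2}$ otherwise.

For a loop $\gamma$, let $e_{ij}(\gamma)$ be the largest probability that Brownian motion started inside $S_j$ reaches the largest inner circle among $S_i,\dots,S_j$ while avoiding $\gamma$. Put $e_{ij}=1$ if $S_j$ is an outer curve. We claim that for $i<j$,
$$\int e_{ij}(\gamma)^{3/2}\,\mathbf 1\{S_i\text{ is the first curve in the list met by }\gamma,\ \gamma\cap S_j\ne\emptyset\}\,\mu(d\gamma)\le Cw(i,j).\tag{4.1}$$
For outer curves, this is the usual bound $CJ^{-2}$ on the mass of loops that cross a half-annulus of ratio $J$.

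Otherwise, rescale the largest of these inner circles to radius $1$, and let $d$ be the radius of $S_j$, which we may assume small. The measure $\mu$ is invariant under translations and under automorphisms of $\mathbb U$. After relaxing the constraints by bounded factors, we may therefore average the centre $z$ of the circles over $B(0,1/10)$. The loops involved have mass at most $C$ times the product of the factors $2^{-2}$.

Fix such a loop, and let $h(y)$ be the probability that Brownian motion from $y$ reaches $\partial B(0,1/2)$ before $\gamma$. This function is subharmonic, with Riesz mass at most $C$ in $B(0,1/4)$. If $\operatorname{dist}(z,\gamma)\le d$, then
$$\sup_{B(z,d)}h\le Cd^{1/2}\qquad\text{and}\qquad\sup_{B(z,d)}h\le C\,\Delta h(B(z,5d)).$$
The first bound is Beurling's estimate. For the second, apply Jensen's formula at radius $4d$ around the nearest point of $\gamma$, and absorb the radii below $d/C$ by Beurling's estimate. The integral over these $z$ of $(\sup h)^{3/2}$ is thus at most $Cd^{9/4}$. This proves (4.1).

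Now let a cell cross from $S_0$ to $S_n$. Call a loop *long* if it meets two of the curves. Each long loop of the cell determines an interval of indices. Choose a minimal subfamily with the same union, and shorten its intervals on the right so that their interiors are disjoint and lie in $[0,n]$. We obtain intervals $[i_m,j_m]$, $m\le k$, carried by distinct loops $\gamma_m$. By the strong Markov property, the probability of escaping from inside $S_n$ while avoiding the cell is at most $\prod_m e_{i_mj_m}(\gamma_m)$.

If $j$ is at distance more than $3$ from these intervals and from $0$ and $n$, loops that are not long form a cell from $S_{j-1}$ to $S_{j+1}$. Such events have probability $o(1)$. They are independent of the long loops, and of each other for indices $6$ apart.

Apply Mecke's formula and (4.1), and sum over the intervals. The expected maximum of the escape probability to the power $3/2$, over cells that cross from $S_0$ to $S_n$, is at most
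$$Cw(0,n)\sum_{k\ge0}\frac{(Cc)^k(2n)^{2k}}{(2k)!}\le Ce^{Cn\sqrt c}\,w(0,n).$$
For $n\ge1$ it is also $o(1)$, by the second paragraph. Taking a geometric mean of the two bounds and summing over $n$ gives the lemma, because $1.9<2$ and $2.1<9/4$. ∎

### 4.2 Explorations and arms

**Lemma 4.2.** *Consider a sequence of models with $\eta\to0$, and charts with $|f'(0)|/\delta\to\infty$.*

*(i) The probability of $k$ alternating crossings of a fixed piecewise smooth rectangle in the chart has the same limit as for ordinary percolation in $\mathbb U$.*

*(ii) Suppose that the marks converge to finitely many distinct points. The driving function of the exploration from one of them, seen from $0$, converges to that of radial $\mathrm{SLE}_6$, on bounded time intervals and until two marks come within a given distance.*

*Proof.* Start with one crossing of a rectangle $V$. Choose a slightly shorter and wider rectangle, leaving in place any side of $V$ that lies on $\partial\mathbb U$, and reveal the cells that meet its complement. With probability $1-o(1)$ these cells are small. What remains is then a state of nearly the same modulus, which is crossed if $V$ is. By $(H_\eta)$ and Smirnov's theorem, the upper limit of the crossing probability is at most Cardy's value. Duality gives the lower bound.

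Tile $V$ by small squares. For a union of tiles that forms a sub-rectangle containing the lower side, the event that the lowest $+$ crossing lies in it is a crossing event. These events are stable under intersection. By inclusion–exclusion, their probabilities determine the law of the lowest crossing at the resolution of the tiles.

By Beurling's estimate, the modulus of the region above the lowest crossing therefore converges in law, to a limit that does not depend on the sequence. Reveal this crossing and the cells below it. This changes the modulus by $o(1)$ and leaves a new state. Induction on $k$ proves (i).

For (ii), explore until the interface leaves a small half-disc. The probability that it stays in a given subdomain and exits through a given arc is a difference of two crossing probabilities. As above, these numbers determine the law of the hull and of the exit point at every fixed resolution; this is the classical argument of [LSW, Sm]. Hence the conformal map of the step and the new positions of the marks have a limit law that does not depend on the sequence.

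By the Markov property we can iterate. The chain of steps thus has the same limit as for ordinary percolation in $\mathbb U$, whose interface converges to $\mathrm{SLE}_6$. We conclude by letting the radius of the half-discs tend to $0$, using the equivalence of chordal and radial $\mathrm{SLE}_6$ [LSW]. ∎

**Lemma 4.3.** *The bounds (2.1) hold for small $\eta$. Moreover, for fixed large $L$ and a chart with $|f'(0)|\ge\varepsilon$, six alternating arms cross the annulus of radii $2/L$ and $1/40$ with probability at most $L^{-5/2}+o(1)$.*

*Proof.* First reveal the cells that meet $B(x,s)$. When the revealed cells lie in $B(x,R)$, reveal those that meet $B(x,LR)$, and let $R'\ge2LR$ be the smallest radius that contains them all. Repeat until $R\ge s'/(2L)$.

On $A_3(s,s')$, each step has either $R'>2LR$ or three alternating arms between radii $2R$ and $LR$. Call this event $E$. By Lemmas 4.1 and 4.2, conditionally on the past,
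$$\mathbf E\big[(R'/R)^{7/4};E\big]\le CL^{7/4-2}+o(1).$$
This is at most $1$ for a suitable $L$ and small $\eta$. Multiplying over the steps gives the bound on $A_3$. For $A_1$, use $1/4$ and Cardy's exponent $1/3$ instead.

For six arms, reveal the cells that meet the complement of $B(0,1/40)$, and explore all interfaces until they reach $B(0,1/80)$. Let $N$ be the number of remaining marks. Among $N$ interfaces that cross this annulus, at least $N/C$ cross one of finitely many fixed rectangles. Lemma 4.2 and RSW give $\mathbf P(N\ge k)\le Ce^{-k/C}+o(1)$.

If there are six arms, we can keep six of the marks and recolour the boundary so that their interfaces all reach the inner disc. There are at most $N^6$ choices. For each one, explore from the six marks in turn, until the conformal radius in the original chart is $C/L$. If two marks come within distance $g$, both interfaces reach the inner disc with conditional probability at most $Cg^{1/4}$.

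Letting $g\to0$, Lemmas 4.2 and 3.3 bound the probability for one choice by $CL^{-35/12}+o(1)$. It remains to truncate $N$ at $C\log L$. ∎

## 5 The influence of a small loop

Let $z$ be the centre of a hexagon, let $\ell\ge\varepsilon$, and let $a$ be a signed measure of total variation at most $1$ on loops in $B(z,\ell)$. For a state $S$ that contains $B(z,2\ell)$, define a signed measure on patterns by
$$\Phi(S)=\int\big(\text{law of the pattern with }\gamma\text{ added}-\text{law of the pattern}\big)\,a(d\gamma).$$
We write $\|\Phi(S)\|$ for its total variation. Let $1-\omega'$ be the largest harmonic measure from $z$ of a monochromatic boundary arc, and put $\omega(S)=\max(\omega',\varepsilon^2)$.

Let $\rho\ge\ell$, and let $B$ be the largest disc in $\Omega$ centred at $z$ with radius at most $\rho$. We say that $(\lambda,a)$ is *symmetric up to scale $\rho$* if the rotation by $2\pi/3$ about $z$ changes both $a$ and the restriction of $\lambda\mu$ to loops in $B$ by at most $\eta(\ell/\rho)^3$ in total variation. Set
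$$v(r)=(\ell/r)^{2+\sigma}\ \text{ for }r\le\rho,\qquad v(r)=v(\rho)(\rho/r)^{2-\sigma/100}\ \text{ for }r\ge\rho .$$

**Proposition 5.1.** *There exist $\eta_0>0$ and $C$ with the following property. If $(H_\eta)$ holds in $\Omega$ with $\eta=\eta_0$, and $(\lambda,a)$ is symmetric up to scale $\rho$, then every state with $B(z,2\ell)\subset D\subset\Omega$ satisfies*
$$\|\Phi(S)\|\le C\,v(r(S))\,\omega(S)^{3/2}.$$

*Proof.* We will choose large constants $L_0,L_1,L_2,L_3$ in this order, and then $\eta_0$. Move the change of exponent in $v$ from $\rho$ to $\rho/L_3$, keeping $v(\ell)=1$. This alters $v$ by a bounded factor.

Let $M\ge1$ be the smallest constant for which the claimed bound holds. It is finite because there are finitely many states. We show that the bound holds with a fixed constant when $r\le L_3\ell$, and with $M/2$ when $r>L_3\ell$. This bounds $M$.

*Step 1: small states.* Let $r\le L_3\ell$. We may assume that $\omega$ is small, so all marks lie in some $B(x,C\omega)$ in the chart at $z$. Adding $\gamma$ only recolours cells that meet $\gamma$, and $\gamma$ lies in $B(0,1/2)$ by Schwarz's lemma. The pattern can change only if two of its interfaces touch these cells. This implies $A_3(C\omega,1/4)$, so $\|\Phi(S)\|\le C\omega^{3/2}$.

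*Step 2: deep cells.* Let $X,s,t$ be as in Lemma 4.1, in the chart at $z$. Take $d_0=C\ell/r$ so that $B(z,4\ell)$ lies within radius $d_0$. In all our uses of this step, $d_0<t/100$ because $L_3$ is large. Reveal some cells that meet $X$, and stop if one of them, $K$, is deep.

As long as the revealed cells avoid $B(z,2\ell)$, they are the same with and without $\gamma$. The pattern of $S$ is then a function of what has been revealed and of the pattern of the new state $S'$. Hence $\Phi$ is a martingale, up to taking images under these functions. We claim that the event that we stop contributes at most
$$o(1)\,Mv(r)s^{1.9}+\varpi\tag{5.1}$$
to $\|\Phi(S)\|$.

Suppose first that $K$ avoids $B(z,2\ell)$. Then $r(S')\ge rd(K)/C$, and $K$ provides a single boundary arc of $S'$ with harmonic measure at least $1-e(K)$. Therefore
$$\|\Phi(S')\|\le CMv(r)\,d(K)^{-2.1}\big(e(K)^{3/2}+\varepsilon^3\big).$$
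Since $d(K)\ge\varepsilon$, Lemma 4.1 gives (5.1) for this part.

Suppose now that $K$ meets $B(z,2\ell)$. As $Mv(r)d(K)^{-2.1}\ge1/C$, it suffices to show that adding $\gamma$ changes the pattern with conditional probability at most $Ce(K)^{3/2}$, up to an error of expectation $\varpi$. Couple the two models so that $K$ keeps its colour.

Each component left after revealing $K$ is bounded by an arc of $K$ and a possibly empty arc $J$ of the earlier boundary, which carries all its marks. In each component, consider the crosscuts $I\subset\partial B(z,2\ell)$ that can be reached from $J$ without entering the disc, and that separate $J$ from a hexagon visited by $\gamma$.

If $\gamma$ avoids $K$, it lies behind a single crosscut. If it meets $K$, the cells that it visits take the colour of $K$, and we recolour them one crosscut at a time. Consider a step at which the pattern changes. Three alternating arms then join $J$ to the cells being recoloured. The two outer arms shield the middle one from $K$, so none of them uses a cell recoloured earlier. Thus $A_3$ occurs between $I$ and $J$.

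By (2.1) and (B), this has probability at most $Cm_I^{3/2}+\varpi$, where $m_I$ is the mass of the Brownian excursions from $J$ that hit $I$. From a point of $I$, Brownian motion hits $K$ before another crosscut with probability at least $1/C$, because $K$ contains the endpoints of $I$. So $\sum m_I$ is at most $C$ times the mass of the excursions that hit the disc. By time reversal, this mass is at most $Ce(K)$. Hence $\sum m_I^{3/2}\le Ce(K)^{3/2}$.

Finally, consecutive crosscuts are separated by crossings of an annulus of width $\ell/2$ by $K$. Their number is therefore bounded by the number of disjoint arcs of diameter $\varepsilon/10$ on the loops of the soup. This number is tight as $\delta\to0$, so the errors add up to $\varpi$ in expectation. This proves (5.1).

Since $v(r)\omega^{3/2}\ge\varepsilon^6$, we can ignore the terms $\varpi$ from now on.

*Step 3: states with small $\omega$.* Let $r>L_3\ell$ and $\omega\le\omega_0:=1/(10L_0)$. The marks lie in $B(x,C\omega)$. Reveal the cells that meet $B(x,s)$, with $s=L_0\omega$.

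The pattern is now determined unless $A_3(C\omega,s)$ occurs. If no cell is deep and all revealed cells lie in $B(x,Js)$, then $r(S')\ge r/C$ and $\omega(S')\le CJs$. By (2.1), Lemma 4.1 and (5.1),
$$\|\Phi(S)\|\le Mv(r)\omega^{3/2}\big(CL_0^{3/2-7/4}+o(1)\big).$$
We fix $L_0$ so that the bracket is at most $1/2$ for small $\eta$.

*Step 4: rectangles.* Let $r>L_3\ell$, with $B(z,r/4)\subset\Omega$. Put $b=2+2\sigma$ if $r\le\rho$, and $b=2-\sigma/200$ otherwise. We claim that for $T\ge1$, every rectangle $Q\subset B(z,r/8)$ with $r(Q)\ge Tr/L_2$ satisfies
$$\|\Phi(Q)\|\le Mv(r/L_2)\big(CT^{-b}+o(1)\big),\tag{5.2}$$
where $C$ does not depend on $L_2$.

Take any sequence with $\eta\to0$. Translate $z$ to $0$ and use $r/L_2$ as the unit of length. Let $\psi_n(Q)$ be the mass that $\Phi(Q)$ gives to the crossing event, divided by $Mv(r/L_2)$. These functions are bounded by $1$ on the lattice rectangles of $\mathcal X_{L_2/8}$. They change sign under a cyclic shift of the labels, since $\Phi(Q)$ has mass zero and does not depend on the choice of boundary colours.

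Let $Q,\tilde Q$ be $s$-close, with $s$ fixed, and build both models from one loop-soup. With probability $1-o(1)$ all cells are small in both charts. The cells that meet $f(B(0,1-4s))$ are then the same, and we give them the same colours.

In both rectangles, reveal the cells that meet the complement of $B(0,r(Q)/8)$. By (5.1), deep cells contribute $o(1)$. If there is none, the new states have $\|\Phi\|\le CMv(r/L_2)$, and they coincide with probability $1-o(1)$. Their contributions agree when the two crossing functions are equal or both constant. Lemma 3.2 therefore gives
$$|\psi_n(Q)-\psi_n(\tilde Q)|\le Cs^{1/40}+o(1).$$
The first case in the proof of that lemma also shows that $\psi_n$ is small when two marks are close.

By the Arzelà–Ascoli theorem, a subsequence converges uniformly to a continuous function $\psi$. The martingale property of $\Phi$ passes to the limit by (5.1) and Lemma 4.2, so $\psi$ is an odd martingale. If $r\le\rho$, the rotation by $2\pi/3$ changes $\Phi$ by at most $C\eta(\ell/\rho)^3=o(1)v(r/L_2)$, so $\psi$ is invariant. Proposition 3.1 applies to a fixed multiple of $\psi$, and gives (5.2).

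*Step 5: the remaining states.* Let $r>L_3\ell$ and $\omega>\omega_0$. In the chart at $z$, reveal the cells that meet the complement of $B(0,1/20)$. Then explore from all marks until the interfaces end or reach $B(0,1/L_1)$.

Deep cells, for $t=1/L_1$, contribute $o(1)Mv(r)$. If there is none, the final state lies in $B(z,r/8)$ and has radius at least $r/(CL_1)$. There are three cases.

- With at most two marks, it contributes nothing.
- With at least six marks, six alternating arms cross the annulus of Lemma 4.3, outside an event of probability $o(1)$.
- With four marks, we apply (5.2) with $T=L_2/(CL_1)$.

On $[r/L_2,r]$, the exponent of $v$ is at most $b-\sigma/200$. Altogether,
$$\|\Phi(S)\|\le Mv(r)\Big(CL_1^{2.1-5/2}+CL_1^{2.1}L_2^{-\sigma/200}+o(1)\Big).$$
We choose $L_1$, $L_2$, $L_3$ and $\eta_0$ so that the bracket is at most $\omega_0^{3/2}/2$. ∎

## 6 Removing the cutoff

### 6.1 Summing the influences

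We interpolate by $\lambda_\tau=(1-\tau)\lambda_0+\tau\lambda_1$ between two kinds of pairs.

(a) Both intensities depend only on the diameter of the loop.

(b) A map $\varphi$ is conformal near $\overline\Omega$, and $\lambda_0=c\mathbf 1\{\operatorname{diam}\gamma\ge\varepsilon\}$, $\lambda_1=c\mathbf 1\{\operatorname{diam}\varphi(\gamma)\ge\varepsilon\}$. Here $\varepsilon$ is small in terms of $\varphi$, and the earlier results are used with cutoff $\varepsilon/C_\varphi$.

In both cases, let $\varepsilon'$ be such that $\lambda_0=\lambda_1$ on loops of diameter more than $\varepsilon'$.

Call a lattice rectangle *$L$-regular* if its extremal length lies in $[1/L,L]$ and no crosscut of diameter at most $\delta^{1/3}$ joins two opposite arcs. Choose a chart in which its marks are $1/C_L$ apart. For a Whitney square $W$ of $\mathbb U$, let $s_W$ be its size, let $t_W$ be its distance to the marks, and let $r_W$ be the conformal radius of $D$ at the image of its centre. The weights
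$$w(W)=(s_W/t_W)^{3/2}\,t_W^{1/30}$$
have a bounded sum, since there are $O(t/s)$ squares with $s_W\asymp s$ and $t_W\asymp t$.

**Lemma 6.1.** *If $\lambda_\tau$ satisfies $(H_{\eta_0})$ in $\Omega$, then for every $L$-regular $Q\subset\Omega$,*
$$\Big|\frac d{d\tau}\mathbf P_{\lambda_\tau}(Q)\Big|\le C_L\,c\sum_Ww(W)\min\big(1,(\varepsilon'/r_W)^{\sigma/20}\big)+C_L\varepsilon+\varpi.$$

*Proof.* By Russo's formula for Poisson processes, the derivative is the effect of adding a loop, integrated against $(\lambda_1-\lambda_0)\mu$.

For dyadic $\ell$ and a hexagon with centre $z$, group the loops of diameter in $(\ell/4,\ell/2]$ whose smallest enclosing disc is centred in that hexagon. A group has mass $C(\delta/\ell)^2$. Let $a$ be the restriction of $(\lambda_1-\lambda_0)\mu$ to the group, divided by $c$ times this mass.

In case (a), $(\lambda_\tau,a)$ is symmetric at all scales. In case (b), only $\ell\asymp\varepsilon$ occurs, and we take $\rho=\varepsilon^{9/10}$. For loops in $B(z,\rho)$,
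$$\operatorname{diam}\varphi(\gamma)=|\varphi'(z)|\operatorname{diam}\gamma\,(1+O(\rho)).$$
The asymmetry is thus $O(\rho^3/\varepsilon^2)=O(\varepsilon^{7/10})$, which is less than $\eta_0(\ell/\rho)^3$. In both cases $v(r)\le(\ell/r)^{2+\sigma/20}$ for $\ell\le r\le1$.

Consider a group with $B(z,L_3\ell)\subset D$ and $z$ in the image of $W$. Then $\omega\asymp\max(\varepsilon^2,s_W/t_W)$. Put $t=\max(t_W,\varepsilon^{100})$. In the chart at $z$, three marks lie within $C\omega t$ of one another.

If $t$ is small, reveal the cells that meet the half-disc of radius $\omega\sqrt t$ around them. The crossing is decided unless an arm leaves this half-disc, which has probability at most $Ct^{1/8}$. We apply Proposition 5.1 to the new state, and treat large cells by Lemma 4.1 and (5.1), as in Step 3. This gives
$$\|\Phi(Q)\|\le C(\ell/r_W)^{2+\sigma/20}\,\omega^{3/2}\,t^{1/8}.$$
If $t$ is not small, this is Proposition 5.1 itself.

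Sum over the $C(r_W/\delta)^2$ hexagons of $W$, over $\ell\le C\min(\varepsilon',r_W)$, and over $W$. At most $C\varepsilon^{-2}$ squares are involved, so the lower bounds imposed on $\omega$ and $t$ cost at most $C\varepsilon$.

Each remaining loop has diameter at least $1/C$ times its distance to $\partial D$. Assign it to a nearby Whitney square $W$ of comparable size in the chart. By conformal invariance, each square receives a bounded mass. By Beurling's estimate, it receives no relevant loop unless $r_W\le C\varepsilon'$.

If such a loop changes the crossing, then both $A_3(Cs_W,t_W/C)$ and $A_1(Ct_W,1/C_L)$ occur, whenever these half-annuli are nonempty. The geometric mean of the bounds (2.1), with weights $6/7$ and $1/7$, is at most $C_Lw(W)$. If one of the half-annuli is not resolved, arms through its bottleneck must reach far enough to connect it to two opposite arcs. By regularity and (B), this has probability $\varpi$. The total mass of loops is $O(\varepsilon^{-2})$, so these errors add up to $\varpi$. ∎

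**Proposition 6.2.** *There exists $c_0>0$ such that for $c\le c_0$, for $\varepsilon$ small and then $\delta$ small, $(H_{\eta_0})$ holds along all the interpolations (a) and (b).*

*Proof.* Let $d(\tau)$ be the maximum of $|\mathbf P_{\lambda_\tau}(Q)-\mathbf P_0(Q)|$ over all lattice rectangles in $\Omega$. Let $d_L(\tau)$ be the maximum over those with extremal length in $[1/L,L]$. Both are continuous in $\tau$.

If the extremal length exceeds $L$, we can enlarge a target arc until it lies in $[L/2,L]$, and this only increases the crossing probability. By RSW and duality, we can therefore fix $L$ so that $d\le d_L+\eta_0/4$.

If a crosscut of diameter at most $\delta^{1/3}$ joins opposite arcs of $Q$, then (B) gives $|\mathbf P_{\lambda_\tau}(Q)-\mathbf P_0(Q)|\le\varpi$. For the other rectangles we have Lemma 6.1. So as long as $d\le\eta_0$ on $[0,\tau]$,
$$d_L(\tau)\le d_L(0)+C_L(c+\varepsilon)+\varpi\le d_L(0)+\eta_0/8,$$
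provided that $c_0$ is small. If $d_L(0)\le\eta_0/8$, continuity shows that $d$ never reaches $\eta_0$.

Starting from $\lambda_0=0$, we find that $d_L\le\eta_0/8$ for every intensity that depends only on the diameter. All our interpolations start from such an intensity. ∎

### 6.2 Convergence and conformal invariance

From now on $0<c\le c_0$.

**Lemma 6.3.** *For fixed $\varepsilon$, the limit $U_\varepsilon(Q)=\lim_{\delta\to0}\mathbf P_{\delta,\varepsilon}(Q_\delta)$ exists. In case (b), with $D\subset\Omega$, the limit of $\mathbf P_{\lambda_1}(Q_\delta)$ is $U_\varepsilon(\varphi(Q))$.*

*Proof.* The number of loops is tight. Those that are very small in the chart lie near the boundary, and RSW shows that they affect the crossing with small probability. With high probability, the others lie in a fixed compact subset of $D$.

Condition on these loops and on the colours of their clusters. For small $\delta$ we see ordinary percolation in a finitely connected domain with monochromatic holes. Apply the argument of Lemma 3.2 in a conformal collar of each boundary component. It allows us to replace that component by an analytic curve, with an arbitrarily small error. For analytic boundaries, convergence and conformal invariance follow from [CN]. We conclude by the conformal invariance of $\mu$. ∎

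**Proposition 6.4.** *The limit $U=\lim_{\varepsilon\to0}U_\varepsilon$ exists, and is continuous and conformally invariant. If $Q_n\to Q$, $\varepsilon_n\to0$, and $\delta_n$ is small enough in terms of $\varepsilon_n$, then $\mathbf P_{\delta_n,\varepsilon_n}(Q_n)\to U(Q)$.*

*Proof.* For some $L$, the rectangles $Q_n$ are eventually $L$-regular, and $r_W$ has a positive limit for each $W$. Interpolate between the cutoffs $\varepsilon_n$ and $\varepsilon'$. By Lemma 6.1, Proposition 6.2 and dominated convergence,
$$\lim_{\varepsilon'\to0}\limsup_n\big|\mathbf P_{\delta_n,\varepsilon_n}(Q_n)-U_{\varepsilon'}(Q)\big|=0.$$
This proves the existence of $U$ and the last assertion. Continuity in the Carathéodory topology follows by a diagonal argument.

If $\varphi$ is conformal near $\overline D$, use the interpolation (b), for which $\varepsilon'=C_\varphi\varepsilon$. It gives $U_\varepsilon(Q)-U_\varepsilon(\varphi(Q))\to0$. The general case follows by continuity. ∎

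### 6.3 Markovian exploration and identification of the limit

For $y=(y_2,y_3,y_4)$ with $y_4<0<y_2<y_3$, write $U(y)$ for the value of $U$ at $(\mathbb H;0,y_2,y_3,y_4)$.

**Lemma 6.5.** *For each $r>0$ there is a random map $G_r$ such that $U(y)=\mathbf E\,U(G_r(y))$ whenever all $|y_j|>r$. There are $k>0$ and a sequence $r\to0$ along which, for smooth compactly supported $F$,*
$$p(r)^{-1}\big(\mathbf EF(G_r(y))-F(y)\big)\to k\,\mathcal AF(y)$$
*locally uniformly in $y$.*

*Proof.* Approximate a disc by lattice domains that are symmetric about an axis through the mark $x_1$, and map them symmetrically onto $\mathbb H$ with $x_1\mapsto0$. Explore from $0$ until the interface leaves $B(0,r)$. Let $K$ be the revealed hull, and let $w$ be the image under $g_K$ of the new mark.

Take a subsequential limit as in Proposition 6.4, jointly with the loop-soup. Give each CLE loop the limiting colour of its largest cell. Put $G_r(y)=g_K(y)-w$. The Markov property and Proposition 6.4 give $U(y)=\mathbf E\,U(G_r(y))$.

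Every finite chain of Brownian loops is eventually present in the discrete model. The following properties therefore pass to the limit.

- The law of $(K,w)$ is invariant under reflection.
- $K$ lies in the filled union of $\overline{B(0,r)}$ and the CLE loops that meet it.
- Given $w$, $K$ and the coloured loops in $K$, the other loops form a CLE in $\mathbb H\setminus K$ with independent fair colours.

Fix a small $t>0$. We have $|w|\le C\operatorname{diam}K$ and $|g_K(y)-y|\le C(\operatorname{diam}K)^2$ for small hulls. On $\{\operatorname{diam}K\le t\}$, the mean of $w$ vanishes by symmetry. This event thus contributes at most
$$C\,\mathbf E[(\operatorname{diam}K)^2;\operatorname{diam}K\le t]\le Ct^{(2-\alpha)/2}p(r)$$
for small $r$, by regular variation and $\alpha<2$.

Two distinct cells of diameter at least $t$ meet $B(0,r)$ with limiting probability $O_t(p(r)^2)$. Indeed, after the first one is found, the remaining soup is dominated by the original one. Hence a large hull $K$ essentially consists of one CLE loop $\gamma$. The map $G_r$ is then close to $g_\gamma-x_\pm(\gamma)$, with the sign given by the colour of $\gamma$.

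We find the law of this loop by subtraction. All the large loops that meet $B(0,r)$ have intensity $p(r)\nu+o(p(r))$, with fair colours. Those that are not in $K$ are found by exploring, in $\mathbb H\setminus K$, the arcs of $\partial B(0,r)$. After uniformization they form a Poisson process of intensity $\nu$, with fair colours.

Stop this second exploration if the explored set reaches diameter $t$, and let $\Lambda$ be its duration. Stopping costs $O_t(p(r)^2)$, and $\mathbf E\Lambda\le Cp(r)$. Until then, the uniformizing maps are within $O(t)$ of the identity. By the compensation formula, the large loops outside $K$ have intensity $(\mathbf E\Lambda)\nu$, up to an error that is negligible relative to $p(r)$ as $r\to0$ and then $t\to0$.

Along a subsequence, the large loops in $K$ therefore have intensity $kp(r)\nu+o(p(r))$ for some $k\ge0$, again with fair colours. This gives the convergence.

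It remains to show that $k>0$. Choose $A$ so that $\operatorname{diam}K\le Ar$ with probability at least $3/4$. On this event, given the exploration, a loop of diameter at least $1/2$ meets $B(0,10Ar)$ with probability at least $p(r)/C$. Let
$$Z=\{z\in B(0,10Ar):\operatorname{Im}z\ge r/A'\}.$$
For large $A'$, the interface visits $Z$ with probability at least $3/4$, by (2.1). A large loop meets $B(0,10Ar)\setminus Z$ with probability at most $CA'p(r/A')$, which is a small multiple of $p(r)$ because $\alpha>1$. So with probability at least $p(r)/C$, both the interface and a large cell meet $Z$.

On this event, add a Brownian loop that winds around $Z$ within distance $r/(2A')$ of it. This loop joins the large cell to the interface, so the exploration now reveals a large cell. The mass of such loops does not depend on $r$.

Let $N$ be their number in the soup, and let $E$ be the event that a large cell is revealed. Mecke's formula gives $\mathbf E[N;E]\ge p(r)/C$. It also gives $\mathbf E[N^2;E]\le Cp(r)$, since removing such loops leaves a large cell that meets $B(0,Cr)$. By the Cauchy–Schwarz inequality, $\mathbf P(E)\ge p(r)/C$. Hence $k>0$. ∎

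*Proof of Theorem 1.1.* Existence and conformal invariance were shown in Lemma 6.3 and Proposition 6.4.

Apply independent copies of $G_r$ to $y$ at rate $1/(kp(r))$. By Lemma 6.5, $U$ is a martingale for this chain as long as all $|y_j|>r$. The generator (1.1) is that of a jump equation with locally Lipschitz coefficients, so its martingale problem is locally well posed. The chain therefore converges to the process $Y$ with generator $\mathcal A$, up to exit times from compact sets. Since $U$ is bounded and continuous, $U(Y)$ is a martingale until a coordinate of $Y$ reaches $0$.

This happens when the trunk first hits $\mathbb R\setminus(y_4,y_2)$, as the loops do not touch $\mathbb R$. The exploration is a continuous curve that almost surely avoids the three points, so the remaining rectangle degenerates at this time. By (2.1), $U(Y)$ tends to $1$ if the trunk hits $(y_2,y_3)$, and to $0$ otherwise. Optional stopping and the target invariance of the trunk give the formula for $U$. ∎
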